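\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mainprop}[main]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\h}{\mathfrak h}
\newcommand{\q}{\mathfrak q}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\tr}{tr}

\title{Every cusp form is the trace of a primary vector:\\
the conjectures of Dong--Mason and Dong--Mason--Nagatomo}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dong and Mason conjectured that every cusp form for $SL_2(\Z)$ is the graded trace of a Monster-invariant Virasoro primary vector of the moonshine module. We prove this. More generally, we determine the traces of the primary vectors, in every weight, for every holomorphic vertex operator algebra of central charge $c\le24$, without assuming the uniqueness of the moonshine module. This proves the conjecture of Dong, Mason and Nagatomo for $c\le24$. We show that their conjecture fails at $c=40$. For arbitrary $c$ we prove it in all sufficiently large weights whenever the weight-one Lie algebra has rank at least three, in particular for all holomorphic lattice theories.
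\end{abstract}

\section{Introduction}

In this paper a \emph{holomorphic VOA} is a simple, rational, $C_2$-cofinite vertex operator algebra $V=\C\one\oplus V_1\oplus\cdots\neq\C\one$ whose only irreducible module is $V$. Its central charge $c$ is a positive multiple of $8$. The graded trace of $v\in V$ is
\[
Z(v)=\tr_V o(v)\,q^{L(0)-c/24},
\]
where $o(v)$ is the zero mode. Let $M=\bigoplus M_k=\C[E_4,E_6]$ be the ring of modular forms for $SL_2(\Z)$, let $\Delta=\eta^{24}$, and let $S_k=\Delta M_{k-12}$. Put
\[
\F_k=\eta^{-c}M_{k+c/2},\qquad \F_k^{(n)}=\eta^{-c}\Delta^nM_{k+c/2-12n}.
\]
We write $f=q^{-c/24}\sum_{n\ge0}a_n(f)q^n$ for $f\in\F_k$, and call the least $n$ with $a_n(f)\ne0$ the \emph{index} of $f$. Thus $\F_k^{(n)}$ consists of the forms of index at least $n$. The cusp forms in $\F_k$ are those of index greater than $c/24$.

Let $P_k=\{v\in V_k: L(n)v=0\text{ for all }n>0\}$ be the space of primary (highest-weight) vectors of weight $k$, and put
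\[
T_k=T_k(V)=Z(P_k).
\]
By Zhu's theorem \cite{Z,DLM}, $T_k\subseteq\F_k$; see \cite[\S3]{H2}. For $k>0$ and $v\in P_k$ we have $o(v)\one=0$, so
\begin{equation}\label{upper}
T_k\subseteq\F_k^{(1)},\qquad\text{and}\qquad T_k\subseteq\F_k^{(2)}\ \text{ if }V_1=0 .
\end{equation}
All graded traces are obtained from those of the primary vectors by universal differential operators, so the spaces $T_k$ are the basic genus-one data of $V$. There are two conjectures about them.

\medskip\noindent
\textbf{Dong--Mason} \cite[Conjecture (A)]{DM1}. \emph{For each $f\in S_k$ there is a Monster-invariant primary vector $v$ of weight $k$ in the moonshine module $V^\natural$ with $Z(v)=f$.}

\medskip\noindent
\textbf{Dong--Mason--Nagatomo} \cite[\S1]{DMN}. \emph{For every holomorphic VOA, each cusp form (with the character dictated by $c$) is the trace of a primary vector.}

\subsection*{Previous results}
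The traces of \emph{arbitrary} vectors were determined by Dong and Mason \cite{DM1} for $V^\natural$, and by Hurley \cite{H2} for $c\le24$ and $V_1\ne0$. Much less was known for primary vectors.
\begin{itemize}
\item The second conjecture was proved for the lattice VOA $V_{E_8}$ in \cite{DMN}, using Waldspurger's theorem on harmonic theta series \cite{W}.
\item For $V^\natural$, families of primary vectors with nonzero trace were found in \cite{DM1,H1}. They prove the first conjecture for $k=12,16,18,20,22,26$, the weights with $\dim S_k=1$.
\item For $c=16,24$ and $V_1\neq0$, the case $k=4$ is settled in \cite{H2}. The general problem is raised in the last section of that paper.
\end{itemize}
We know of no holomorphic VOA other than $V_{E_8}$ for which the second conjecture had been proved, even in large weight.

\subsection*{New results}

\begin{main}\label{A}
Let $V$ be a holomorphic VOA with $c\le24$. For every $k\ge1$,
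\[
T_k(V)=\begin{cases}
\eta^{16}M_{k-8}& c=8,\\
\eta^{8}M_{k-4}& c=16,\\
M_k& c=24,\ V_1\ne0,\\
S_k& c=24,\ V_1=0.
\end{cases}
\]
In particular the Dong--Mason conjecture is true, and the Dong--Mason--Nagatomo conjecture is true for $c\le24$.
\end{main}

So \eqref{upper} is the only constraint. Monster-invariance is obtained by averaging, since automorphisms preserve $P_k$ and $Z$. The last case covers every $V$ with $c=24$ and $V_1=0$, whether or not $V\cong V^\natural$. It shows that such a $V$ has the same graded traces as $V^\natural$, which is the case left open in \cite{H2}.

For a positive-definite even unimodular lattice $L$, let $V_L$ be the lattice VOA and $\widetilde V_L$ its $\Z_2$-orbifold by a lift of $-1$ \cite{FLM,DGM,EMS}. Both are holomorphic. For the Leech lattice $\Lambda$ we have $\widetilde V_\Lambda=V^\natural$.

\begin{main}\label{B}
Let $V$ be a holomorphic VOA of any central charge.
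\begin{enumerate}
\item[(i)] If the Lie algebra $V_1$ has rank at least $3$, for instance if $V=V_L$, then $T_k(V)=\eta^{-c}S_{k+c/2}$ for all sufficiently large $k$.
\item[(ii)] If $V=\widetilde V_L$, then $T_k(V)$ contains every cusp form in $\F_k$ for all sufficiently large $k$.
\end{enumerate}
\end{main}

The restriction to large $k$ is necessary, and the threshold in (i) cannot be independent of $c$.

\begin{mainprop}\label{C}
If $V=V_{E_8}^{\otimes r}$ and $k<2r=c/4$, then every element of $T_k(V)$ vanishes at $\tau=e^{2\pi\ii/3}$. In particular, for $r=5$ the cusp form $\eta^8=\eta^{-40}\Delta^2\in\F_4$ is not in $T_4(V)$, so the Dong--Mason--Nagatomo conjecture is false at $c=40$.
\end{mainprop}

We do not settle the large-weight statement for the remaining holomorphic VOAs, which have $c\ge32$ and $V_1$ of rank at most $2$.

\subsection*{Method}
We do not write down the primary vectors. Instead we regard $Z(v)$ as a function of a formal coordinate on the torus, and show that a form lies in $T_k$ as soon as it occurs as a function independent of the coordinate. An isotropic current $u\in V_1$ gives a form $f$ of weight $N$ which occurs multiplied by \emph{any} function of the coordinate of degree at most $N$. This is reminiscent of the use of a null current in the DDF construction \cite{DDF}. The main step, Proposition~\ref{key}, shows that this property survives differentiation and multiplication by Eisenstein series, with a controlled loss of degree. The spaces $T_k$ therefore contain the differential module generated by $f$ up to weight $2N$, and commutative algebra shows that this is enough. Two further arguments treat a general $V$ with $c=24$ and $V_1=0$ (Section~\ref{transfer}), and the low Fourier coefficients when $V_1$ is abelian (Section~\ref{large}).

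\section{Preliminaries}

\subsection*{The Virasoro decomposition}
$V$ has a nondegenerate symmetric invariant bilinear form with $(\one,\one)=1$, for which $L(n)$ and $L(-n)$ are adjoint \cite{Li}. Since $c>1$, the Virasoro vacuum module and the Verma modules of positive weight are irreducible \cite{KR}. It follows by induction on $k$ that the form is nondegenerate on $P_k$, that $P_k$ is the orthogonal complement of $\sum_{n>0}L(-n)V_{k-n}$ in $V_k$, and that $V$ is a direct sum of irreducible Virasoro modules generated by primary vectors.

For $v\in P_k$ put
\[
\sigma_n(v)=\sum_i(e_i,o(v)e_i),\qquad \{e_i\}\text{ an orthonormal basis of }P_n .
\]
We use the standard Ward identities: a three-point function of Virasoro descendants of three primary vectors is a universal multiple of the three-point function of the primary vectors themselves. Here \emph{universal} means depending only on $c$, the weights and the Virasoro monomials involved. In particular, for $v\in P_k$ with $k>0$,
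\begin{equation}\label{blocks}
Z(v)=\sum_{n\ge1}\sigma_n(v)\chi_{n,k}(q),\qquad \chi_{n,k}=q^{n-c/24}(1+O(q)),
\end{equation}
with universal series $\chi_{n,k}$.

\subsection*{Zhu's recursion}
Zhu's second VOA structure on $V$ is $Y[v,z]=Y(e^{zL(0)}v,e^z-1)$, with conformal vector $\omega-\frac c{24}\one$. We write $L_n=L[n]$ for its Virasoro operators and $V_{[k]}$ for its weight spaces. The two structures are isomorphic by an operator of the form $\exp(\sum_{i>0}r_iL(i))$. This operator fixes every primary vector, so $P_k$ is the same for both. Zhu's theorem says that $Z(V_{[k]})\subseteq\F_k$. We put $\F=\bigoplus_k\F_k$. Note that $\F_k=0$ for odd $k$.

\begin{proof}[Proof of Proposition \ref{C}]
The space $V_{[k]}$ is spanned by tensors $v_1\otimes\dots\otimes v_r$ of homogeneous vectors, and such a tensor has trace $\prod Z(v_i)$. If $k<2r$, some $v_i$ has weight $0$ or $1$. Then $Z(v_i)$ is a multiple of $E_4/\eta^8$ or is zero, so it vanishes at $e^{2\pi\ii/3}$. The form $\eta^8$ does not vanish there.
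\end{proof}

Let $\partial=q\frac d{dq}-\frac k{12}E_2$ be the modular derivative on forms of weight $k$, where $E_2=1-24q-\cdots$. It is a derivation and $\partial\eta=0$. Let $R=\bigoplus R_m$ be the graded algebra of operators generated by $M$ and $\partial$, with $\partial$ of degree $2$. For even $p\ge4$ put
\[
G_p=-\frac{B_p}{p!}+\frac2{(p-1)!}\sum_{n\ge1}\sum_{d\mid n}d^{p-1}q^n\in M_p,
\]
where $B_p$ is the Bernoulli number. Put $G_p=0$ for all other $p$, including $p=2$. For $w\in V$ and $j\ge2$,
\begin{align}
Z(L_{-1}w)&=0,\label{ward1}\\
Z(L_{-j}w)&=\delta_{j2}\,\partial Z(w)+\sum_{i\ge0}\beta_{ij}\,G_{i+j}\,Z(L_iw),
\qquad \beta_{ij}=(-1)^i\binom{i+j-1}{i+1}.\label{ward2}
\end{align}
Equation \eqref{ward1} and the case $j=2$ are due to Zhu; see \cite[(2.1), (2.2)]{DM1}. The other cases follow by induction on $j$, because \eqref{ward1} gives
\[
(j-1)Z(L_{-j-1}w)=-Z(L_{-j}L_{-1}w),\qquad Z(L_iL_{-1}w)=(i+1)Z(L_{i-1}w).
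\]
Consequently the trace of a level-$m$ descendant of a primary vector $v$ is $DZ(v)$ for a universal $D\in R_m$.

\subsection*{The weight-one Lie algebra}
We use the following known results.
\begin{enumerate}
\item[(F1)] \cite[Theorem 1 and \S4]{M} The Lie algebra $V_1$ is reductive, with invariant form given by $u(1)v=\langle u,v\rangle\one$. Its simple ideals have positive integral levels. Any Cartan subalgebra $\h$ equals $\C\otimes L$ for a positive-definite even lattice $L$ with $\h\subset V_L\subseteq V$.
\item[(F2)] \cite{DM2} If $c=8$, then $V_1$ has type $E_8$. If $c=16$, it has type $E_8^2$ or $D_{16}$. If $c=24$, then $V_1=0$, or $V_1$ is semisimple, or $V_1$ is abelian of dimension $24$ and $V\cong V_\Lambda$.
\item[(F3)] \cite{S,EMS} If $c=24$ and $V_1$ is simple, then it has type $A_6$, $A_{24}$, $B_{12}$, $C_4$ or $D_{24}$.
\end{enumerate}

\section{Traces in a variable coordinate}

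Let $\cO=\C[t_1,t_2,\dots]$, graded by $\deg t_i=i$, and put
\[
\gamma=\exp\Big(\sum_{i\ge1}t_iL_i\Big).
\]
This is the action on $V$ of a generic change of coordinate (cf.\ \cite{FBZ}). Define
\[
\Phi:V\to\cO\otimes\F,\qquad \Phi(w)=Z(\gamma w),\qquad X=\Phi(V).
\]
The map $\Phi$ sends $V_{[k]}$ into $\bigoplus_j\cO_j\otimes\F_{k-j}$, so $X$ is a graded subspace for the total degree.

By the Baker--Campbell--Hausdorff formula, for each $i\geq1$ there is a derivation $\ell_i$ of $\cO$, of degree $-i$, with $\ell_i\gamma=L_i\gamma$. Hence
\begin{equation}\label{ell}
Z(L_i\gamma w)=\ell_i\Phi(w)\qquad(i\ge1).
\end{equation}

\begin{lemma}\label{const}
If $f\in\F_k$ and $1\otimes f\in X$, then $f\in T_k$.
\end{lemma}

\begin{proof}
Choose $w\in V_{[k]}$ with $\Phi(w)=1\otimes f$. Setting $t=0$ gives $Z(w)=f$. Applying products of the $\ell_i$ first gives
\begin{equation}\label{kill}
Z(xw)=0\quad\text{for every nonempty monomial $x$ in }L_1,L_2,\dots.
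\end{equation}
Choose a homogeneous basis $\{v_\alpha\}$ of $\bigoplus_{j<k}P_j$ such that the nonzero $Z(v_\alpha)$ are linearly independent. Write $w=v+\sum w_\alpha$, where $v\in P_k$ and $w_\alpha$ is a descendant of $v_\alpha$. If $Z(v_\alpha)=0$, then $Z$ vanishes on the Virasoro module generated by $v_\alpha$, so we may delete $w_\alpha$ without changing $\Phi(w)$.

Suppose some nonzero $w_\alpha$ remains, and choose one for which the weight $j$ of $v_\alpha$ is least. By irreducibility there is a polynomial $x$ in $L_1,L_2,\dots$, lowering weight by $k-j>0$, with $xw_\alpha=v_\alpha$. By minimality of $j$, the vector $xw$ is a linear combination of vectors $v_\beta$ of weight $j$ with $Z(v_\beta)\ne0$, and $v_\alpha$ has coefficient $1$. So $Z(xw)\ne0$, contrary to \eqref{kill}. Hence $f=Z(v)$.
\end{proof}

Say that a form $g\in\F_h$, with $h\geq0$, has \emph{reach} $s$ if $\psi g\in X$ for all $\psi\in\cO$ of degree at most $s$. The forms of weight $h$ and reach $s$ make up a vector space.

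\begin{proposition}\label{key}
Suppose $g\in\F_h$ has reach $s$. Then $G_pg$ has reach $s-p$ for all even $p\geq4$, and $\partial g$ has reach $s-2$. Consequently
\[
R_m\,g\subseteq T_{h+m}\qquad(0\le m\le s).
\]
\end{proposition}

\begin{proof}
In the completed Virasoro algebra over $\cO$, write
\begin{equation}\label{ad}
\gamma L_{-n}\gamma^{-1}=\sum_{j=2}^nC_{nj}L_{-j}+A_n\qquad(n\ge2),
\end{equation}
where $A_n$ is an $\cO$-linear combination of the central element and the $L_i$ with $i\ge-1$. Here $C_{nj}\in\cO_{n-j}$ and $C_{nn}=1$, and we set $C_{nj}=0$ for $j>n$. The unitriangular matrix $C$ has an inverse $C'$ with $C'_{pn}\in\cO_{p-n}$.

Since $\ell_i(\gamma L_{-n}\gamma^{-1})=[L_i,\gamma L_{-n}\gamma^{-1}]$, we have $\ell_iC_{nj}=(j+2i)C_{n,j+i}$. Differentiating $C'C=1$ therefore gives
\begin{equation}\label{MC}
\sum_n(\ell_iC'_{pn})\,C_{nj}=-(p+i)\,\delta_{p,i+j}\qquad(i\ge1,\ j\ge2).
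\end{equation}

Fix $2\le p\le r\le s$ and $\psi\in\cO_{r-p}$. By hypothesis there are $w_2,\dots,w_p\in V$ with $\Phi(w_n)=C'_{pn}\psi g$. Put
\[
w=\sum_{n=2}^pL_{-n}w_n,\qquad\text{so that}\qquad
\Phi(w)=\sum_nZ\big((\gamma L_{-n}\gamma^{-1})\,\gamma w_n\big).
\]
Let $\ell_0$ denote multiplication by $h$. Since $\Phi(w_n)\in\cO\otimes\F_h$, equation \eqref{ell} holds for $w_n$ with $i=0$ as well. By \eqref{ward1} and \eqref{ell}, the terms $A_n$ contribute an element of $\cO_rg$ to $\Phi(w)$, and $\cO_rg\subseteq X$. So the contribution of the other terms of \eqref{ad} also lies in $X$. By \eqref{ward2}, that contribution is
\[
\sum_{n,j}C_{nj}\Big(\delta_{j2}\,C'_{pn}\psi\,\partial g+\sum_{i\ge0}\beta_{ij}\,\ell_i(C'_{pn}\psi)\,G_{i+j}\,g\Big).
\]
By the Leibniz rule for $i\ge1$, the relation $C'C=1$ and \eqref{MC}, it equals
\begin{equation}\label{rel}
\delta_{p2}\,\psi\,\partial g+\mu_p\,\psi\,G_p\,g+\sum_{i\ge1}\beta_{ip}\,(\ell_i\psi)\,G_{p+i}\,g,
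\end{equation}
where
\[
\mu_p=(p-1)h-\sum_{i=1}^{p-2}(-1)^i(p+i)\binom{p-1}{i+1}.
\]
For $p\ge3$ the last sum vanishes when extended to $-1\le i\le p-2$, being a $(p-1)$st difference of a linear function. The two added terms are $-(p-1)$ and $p(p-1)$. Hence
\[
\mu_p=(p-1)(h+p-1)\ne0\qquad(p\ge3).
\]

We have shown that \eqref{rel} lies in $X$ whenever $\deg\psi+p\le s$. Since $\ell_i\psi$ has degree $\deg\psi-i$, induction on $\deg\psi$, for all $p\geq3$ at once, gives $\psi G_pg\in X$ whenever $\deg\psi+p\le s$. The case $p=2$ of \eqref{rel} then gives $\psi\,\partial g\in X$ whenever $\deg\psi+2\le s$.

Finally, $R$ is generated by $G_4$, $G_6$ and $\partial$. So every element of $R_mg$ has reach $s-m$, and Lemma~\ref{const} applies.
\end{proof}

Isotropic currents supply forms of large reach. The trace computation below follows the proof of \cite[Theorem 3]{DMN}.

\begin{lemma}\label{null}
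\begin{enumerate}
\item[(a)] Let $u\in V_1$ with $\langle u,u\rangle=0$, and let $N\geq1$. Then
\[
f_{N,u}=\tr_V u(0)^Nq^{L(0)-c/24}
\]
lies in $\F_N$ and has reach $N$.
\item[(b)] Let $V=V_L$, let $u\in\C\otimes L$ be isotropic, and let $N\geq2$ be even. Then the same form $f_{N,u}$ has reach $N$ with respect to $\widetilde V_L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The modes $u(n)$ commute with each other. So the vertex operator of $Y(u,x_1)\cdots Y(u,x_N)\one$ is $\prod_iY(u,z+x_i)$. A weight-preserving monomial in the $u(n)$ other than $u(0)^N$ contains a mode with $n>0$. It is therefore nilpotent on each weight space and has trace zero. Thus
\[
Z\big(Y(u,x_1)\cdots Y(u,x_N)\one\big)=f_{N,u}\prod_i(1+x_i)^{-1}.
\]
Since $Y[u,z]=e^zY(u,e^z-1)$, this says that
\begin{equation}\label{flat}
Z\big(Y[u,z_1]\cdots Y[u,z_N]\one\big)=f_{N,u}.
\end{equation}
In particular $f_{N,u}=Z(u[-1]^N\one)\in\F_N$.

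The vector $u$ is primary of weight one, so $[L_i,Y[u,z]]=\frac d{dz}\big(z^{i+1}Y[u,z]\big)$. Exponentiating gives
\[
\gamma Y[u,z]\gamma^{-1}=\rho'(z)\,Y[u,\rho(z)],\qquad \rho(z)=\exp\Big(\sum_it_iz^{i+1}\frac d{dz}\Big)z .
\]
With \eqref{flat} and $\gamma\one=\one$ we obtain
\[
\Phi\big(Y[u,z_1]\cdots Y[u,z_N]\one\big)=\rho'(z_1)\cdots\rho'(z_N)\,f_{N,u}.
\]
Write $\rho'(z)=1+\sum_{i\geq1} b_iz^i$. Then $b_i\in\cO_i$ is $(i+1)t_i$ plus a polynomial in $t_1,\dots,t_{i-1}$, so the $b_i$ generate $\cO$. Taking coefficients, we see that $X$ contains $f_{N,u}$ times any product of at most $N$ of the $b_i$. These products include all monomials in the $b_i$ of degree at most $N$.

(b) Recall that $\widetilde V_L$ is the sum of the fixed-point subalgebra $V_L^+$ and the integral-weight part of the twisted module. For even $N$, all the vectors used in (a) lie in $V_L^+$. So it suffices to prove \eqref{flat}, up to a nonzero factor, for the trace on $\widetilde V_L$.

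On $V_L^+$ only $u(0)^N$ contributes, as before. It gives $\frac12f_{N,u}$, because the involution interchanges the Fock spaces of $\alpha$ and $-\alpha$, and $u(0)$ kills the Fock space of $0$. On the twisted module the vertex operator is again $\prod_iY(u,z+x_i)$, since the correction terms in the twisted vertex operators of \cite[\S9.2]{FLM} are contractions, which vanish when $\langle u,u\rangle=0$. The modes $u(n)$ still commute, but now $n\in\frac12+\Z$. Every weight-preserving monomial is therefore nilpotent, and the twisted part contributes zero.
\end{proof}

\section{Differential ideals of modular forms}

\begin{lemma}\label{ideal}
Let $F\in M_h$ have nonzero constant term. Then $R_mF=M_{h+m}$ for all $m\ge\max(0,h-6)$.
\end{lemma}

\begin{proof}
We may assume $h>0$. The space $I=RF$ is a graded ideal of $M$ stable under $\partial$. We must show that it contains $M_j$ for all $j\ge2h-6$.

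No irreducible factor $p$ of $F$ divides $\partial p$. Otherwise $\partial p\in pM_2=0$. The constant term of $\partial p$ is a nonzero multiple of that of $p$, so $p$, and hence $F$, would be a cusp form.

Put $F_0=F$. As long as $F_i$ is not constant, let $e_i$ be the product of its distinct irreducible factors, and put $F_{i+1}=F_i/e_i$. Let $h_i$ be the weight of $F_i$, and let $\epsilon_i=h_i-h_{i+1}\ge4$ be the weight of $e_i$. By the Leibniz rule and the previous paragraph, $\partial F_i=F_{i+1}e_i'$, where $e_i'$ has weight $\epsilon_i+2$ and is coprime to $e_i$. So $M/(e_i,e_i')$ has Hilbert series
\[
\frac{(1-x^{\epsilon_i})(1-x^{\epsilon_i+2})}{(1-x^4)(1-x^6)},
\]
a polynomial of degree $2\epsilon_i-8$. It follows that
\begin{equation}\label{ci}
(F_i,\partial F_i)\ \text{ agrees with }\ (F_{i+1})\ \text{ in all weights }\ \ge h_{i+1}+2\epsilon_i-6=2h_i-h_{i+1}-6 .
\end{equation}

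We claim that, for $i\ge1$, the ideal $I$ contains $(F_i)$ in all weights $\ge2h-h_i-6$. For $i=1$ this follows from \eqref{ci}. Suppose it holds for $i$. The identity $A\,\partial F_i=\partial(AF_i)-(\partial A)F_i$ shows that $I$ contains $(F_i,\partial F_i)$ in all weights $\ge2h-h_i-4$. Both this bound and the bound in \eqref{ci} are at most $2h-h_{i+1}-6$, so the claim holds for $i+1$. Eventually $F_i$ is a nonzero constant and $h_i=0$, which gives the lemma.
\end{proof}

\begin{proposition}\label{crit}
Let $0\ne f\in\F_N$ have reach $N$ and index $n$. Then $\F_k^{(n)}\subseteq T_k$ whenever
\[
\max\big(N,\ 2N+\tfrac c2-12n-6\big)\le k\le2N .
\]
\end{proposition}

\begin{proof}
Write $f=\eta^{24n-c}F$, where $F\in M_{N+c/2-12n}$ has nonzero constant term. Since $\partial\eta=0$, Lemma~\ref{ideal} gives $R_{k-N}f=\F_k^{(n)}$. Now apply Proposition~\ref{key}.
\end{proof}

\section{Theorem \ref{A} for $V_1\ne0$ and for the moonshine module}\label{small}

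Assume $c\le24$, and that $V_1\ne0$ or $V=V^\natural$. Put
\[
(n,N_0)=\begin{cases}(1,8)&c=8,\\ (1,4)&c=16\text{ or }24,\ V_1\ne0,\\ (2,12)&V=V^\natural.\end{cases}
\]
Theorem \ref{A} asserts that $T_k=\F_k^{(n)}$ for all $k\ge1$.

\begin{lemma}\label{seed}
For every $N=4t\ge N_0$, with $t\in\Z$, there is a form in $\F_N$ of reach $N$ and index exactly $n$.
\end{lemma}

\begin{proof}
Suppose first that $V_1\neq0$ is semisimple, and let $u$ be an isotropic vector in a Cartan subalgebra. Then $a_0(f_{N,u})=0$ and $a_1(f_{N,u})=\sum_\alpha\alpha(u)^N$, summed over the roots. By Lemma~\ref{null}(a), it suffices to make this sum nonzero.

\emph{$V_1$ semisimple but not simple.} Choose unit vectors $x,y$ in the real spans of the coroots of two different simple ideals, and put $u=x+\ii y$. Each root vanishes on $x$ or on $y$, and $4\mid N$. So the sum is $\sum\alpha(x)^N+\sum\alpha(y)^N>0$.

\emph{$V_1$ simple.} The possible types are given by (F2) and (F3). In the standard coordinates for the root systems, take $u=(1,\ii,-1,-\ii,0,\dots,0)$ in type $A$ and $u=(1,\ii,0,\dots,0)$ otherwise. Since $(\pm1\pm\ii)^N=(-4)^t$, the sums are as follows.
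\[
\begin{array}{l|l}
A_\ell\ (\ell=6,24)&8(\ell-3)+8(-4)^t+4\cdot16^t\\
B_{12}&84+4(-4)^t\\
C_4&16+4(-4)^t+4\cdot16^t\\
D_\ell\ (\ell=16,24)&8(\ell-2)+4(-4)^t\\
E_8&48+4(-4)^t+128(-4)^{-t}
\end{array}
\]
The first four are nonzero for $t\ge1$, and the last is nonzero for $t\ge2$.

\emph{$V=V_\Lambda$.} Let $L$ be the Niemeier lattice with root system $A_1^{24}$. The weight-one space of $\widetilde V_L$ is $(V_L^+)_1$, which is abelian of dimension $24$. So $\widetilde V_L\cong V_\Lambda$ by (F2); see also \cite{DGM}. By Lemma~\ref{null}(b), the form found above for $V_L$ also serves for $V_\Lambda$.

\emph{$V=V^\natural$.} By Lemma~\ref{null}(b) we may use
\[
f_{N,u}=\Delta^{-1}\sum_{\alpha\in\Lambda}\langle\alpha,u\rangle^Nq^{\langle\alpha,\alpha\rangle/2}.
\]
This has index $2$ if the sum of $\langle\alpha,u\rangle^N$ over the minimal vectors is nonzero. In the usual coordinates, scaled by $\sqrt8$, the minimal vectors $x$ have shapes $(\pm4^2,0^{22})$, $(\pm2^8,0^{16})$ and $(\mp3,\pm1^{23})$ \cite[Ch.~4, \S11]{CS}. Choose $u$ so that $\langle\alpha,u\rangle=x_1+\ii x_2$. There are $77$ octads containing both of the first two positions, and $352$ containing exactly one. So the unordered pair $\{|x_1|,|x_2|\}$, when it is not $\{0,0\}$, is distributed as follows, with all signs and orders equally frequent.
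\[
\begin{array}{c|cccccc}
\text{pair}&\{4,4\}&\{4,0\}&\{2,2\}&\{2,0\}&\{3,1\}&\{1,1\}\\ \hline
\text{number}&4&176&77\cdot2^7&352\cdot2^7&2\cdot2^{12}&22\cdot2^{12}
\end{array}
\]
Since $3+\ii=(1+\ii)(2-\ii)$, we get $\sum(x_1+\ii x_2)^{4t}=(-4)^ts_t$, where
\[
s_t=4\cdot256^t+176(-64)^t+9856\cdot16^t+45056(-4)^t+8192\operatorname{Re}\big((2-\ii)^{4t}\big)+90112 .
\]
One finds $s_1=s_2=0$, as required by $S_4=S_8=0$, and $s_3=154828800$. For $t\ge4$,
\[
\frac{s_t}{256^t}\ge4-\frac{176}{4^4}-\frac{45056}{64^4}-8192\Big(\frac{25}{256}\Big)^4>2 .
\]
So $s_t\ne0$ for all $t\ge3$.
\end{proof}

We now prove that $T_k=\F_k^{(n)}$. By \eqref{upper}, only the inclusion $\supseteq$ is needed. The space $\F_k^{(n)}$ is zero if $k$ is odd or $0<k<N_0$, so let $k\ge N_0$ be even.

If $k\le2N_0$, apply Proposition~\ref{crit} with $N=N_0$. This is allowed because $N_0+c/2-12n$ is $0$ or $4$. If $k>2N_0$, let $N$ be the least multiple of $4$ with $2N\ge k$. Then $N_0<N\le k$ and $2N-6\le k\le2N$. Since $c/2-12n\le0$, Proposition~\ref{crit} applies again.

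This proves Theorem~\ref{A} when $V_1\neq0$ or $V=V^\natural$, and with it the Dong--Mason conjecture. \qed

\section{Theorem \ref{A} for $c=24$ and $V_1=0$}\label{transfer}

Let $V$ be any holomorphic VOA with $c=24$ and $V_1=0$. We show that certain canonical primary vectors have the same traces in $V$ as in $V^\natural$. This is an elementary version of the rigidity of low-genus partition functions, for which see \cite{GV,CC}.

The character of $V$ is $j-744$, so the numbers $\dim P_n$ are the same as for $V^\natural$. For $n\ge2$ and $k\ge0$, define $\kappa_{n,k}\in P_k$ by $(\kappa_{n,k},v)=\sigma_n(v)$ for all $v\in P_k$. Put
\[
\varphi_{n,k}=Z(\kappa_{n,k})\in T_k(V),\qquad g_k(m,n)=(\kappa_{m,k},\kappa_{n,k})=g_k(n,m).
\]
Then $\varphi_{n,0}=(\dim P_n)(j-744)$, and \eqref{blocks} gives
\begin{equation}\label{sym}
\varphi_{n,k}=\sum_{m\ge2}g_k(m,n)\,\chi_{m,k}\qquad(k>0).
\end{equation}

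\begin{lemma}\label{rigid}
The forms $\varphi_{n,k}$ are the same for $V$ and $V^\natural$.
\end{lemma}

\begin{proof}
Let $\{e_i\}$ be an orthonormal basis of $P_n$, and put $\Psi_n(z)=\sum_iZ(Y[e_i,z]e_i)$. For each $\tau$, this torus two-point function is the Laurent expansion of an elliptic function of $z$ whose poles lie on its period lattice $2\pi\ii(\Z+\Z\tau)$ \cite[\S4]{Z}.

By invariance and skew-symmetry, the component of $\sum_iY[e_i,z]e_i$ in $P_k$ is $(-1)^{n+k}z^{k-2n}\kappa_{n,k}$. By the Ward identities, the other components are universal descendants of these. Hence
\begin{equation}\label{ope}
\Psi_n(z)=\sum_{k\ge0}(-1)^{n+k}z^{k-2n}\Big(\varphi_{n,k}+\sum_{l\ge1}z^lD_{n,k,l}\,\varphi_{n,k}\Big)
\end{equation}
with universal $D_{n,k,l}\in R_l$.

Write $\delta$ for the difference between a quantity for $V$ and the same quantity for $V^\natural$. We use induction on $n\geq2$. Suppose that $\delta\varphi_{m,k}=0$ for $2\le m<n$ and all $k$, and let $k>0$. By \eqref{sym} and the symmetry of $g_k$, we have $\delta g_k(m,n)=0$ for $m<n$. By \eqref{sym} again, $\delta\varphi_{n,k}=O(q^{n-1})$. Since $\delta\varphi_{n,k}$ is a modular form of weight $k$, it vanishes if $k<12(n-1)$. Also $\delta\varphi_{n,0}=0$.

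As $12(n-1)>2n$, equation \eqref{ope} gives $\delta\Psi_n(z)=O(z)$. An elliptic function without poles is constant, so $\delta\Psi_n=0$. Now \eqref{ope} and induction on $k$ give $\delta\varphi_{n,k}=0$ for all $k$.
\end{proof}

The VOA $V^\natural$ has a real form on which the invariant form is positive definite \cite[Ch.~12]{FLM}. For fixed $k>0$ its vectors $\kappa_{n,k}$ are real, so their span $K\subseteq P_k$ is nondegenerate. By \eqref{blocks}, $Z$ vanishes on the orthogonal complement of $K$ in $P_k$. Thus the $\varphi_{n,k}$ span $T_k(V^\natural)$, which is $S_k$ by Section~\ref{small}. By Lemma~\ref{rigid}, $S_k\subseteq T_k(V)$. With \eqref{upper}, this completes the proof of Theorem~\ref{A}. \qed

\section{Arbitrary central charge: proof of Theorem \ref{B}}\label{large}

Let $\h$ be a Cartan subalgebra of $V_1$, with $\dim\h\ge3$. By (F1), $V$ is a module over a lattice subalgebra $V_L$ with $\h=\C\otimes L$. So $\h$ acts semisimply on $V$. Its weights, which we call \emph{charges}, lie in the dual lattice $L^*$ and include all of $L$. Let $n_0\ge1$ be the least $n$ such that $V_n$ has a nonzero charge. Throughout this section $k$ is even. We treat the Fourier coefficients from $n_0$ on and those below $n_0$ separately.

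\subsection{The coefficients from $n_0$ on}

\begin{proposition}\label{high}
$\F_k^{(n_0)}\subseteq T_k$ for all sufficiently large $k$.
\end{proposition}

\begin{proof}
Say that a line in $\h$ \emph{occurs} in $V_n$ if it contains a nonzero charge of $V_n$. Infinitely many lines occur in $V$. So there are integers $n_0<n_1<\cdots$ such that some line occurs for the first time in each $V_{n_i}$. Fix an integer $s\ge c/24$. Let $\lambda_1,\dots,\lambda_r\in L^*$ represent the distinct lines that occur in weights at most $n_s$.

We claim that, for large $N$, the functions $\langle\lambda_j,u\rangle^N$ are linearly independent on the cone $\mathcal N=\{u\in\h:\langle u,u\rangle=0\}$. Since $\dim\h\ge3$, the cone is irreducible and spans $\h$, so the ratio of two of the $\lambda_j$ is a nonconstant function on it. Hence there is a holomorphic arc $u(x)$ in $\mathcal N$ such that the functions $\langle\lambda_j,u(x)\rangle$ are nonzero at $x=0$ and have distinct logarithmic derivatives $d_j$ there. The Wronskian of their $N$th powers at $0$ is $\prod_j\langle\lambda_j,u(0)\rangle^N$ times a polynomial in $N$ with leading coefficient $\prod_{i<j}(d_j-d_i)\ne0$. This proves the claim.

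Let $N$ be large and even, and let $H$ be the span of the forms $f_{N,u}$ with $u\in\mathcal N$. Every element of $H$ has reach $N$ and index at least $n_0$. For $n\le n_s$,
\[
a_n(f_{N,u})=\sum_jm_{nj}\langle\lambda_j,u\rangle^N,
\]
where $m_{nj}$ is positive if the line of $\lambda_j$ occurs in $V_n$, and zero otherwise. By the claim and the choice of the $n_i$, the functionals $a_{n_0},\dots,a_{n_s}$ are linearly independent on $H$. So $H$ contains a form $f$ of index $n_0$. It also contains forms of at least $s+1$ different indices not exceeding $n_s$, and hence a form $g$ whose index $\nu$ satisfies $c/24\le\nu\le n_s$.

Given a large $k$, take $N$ to be the least even integer with $2N\ge k$. Then $2N-2\le k\le2N$, and Proposition~\ref{crit} applied to $g$ gives $\F_k^{(\nu)}\subseteq T_k$. Proposition~\ref{key} gives $M_{k-N}f\subseteq T_k$. Once $\dim M_{k-N}\ge n_s$, the space $M_{k-N}f$ contains forms of each index $n_0,\dots,\nu-1$. Together with $\F_k^{(\nu)}$, these span $\F_k^{(n_0)}$.
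\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(ii)]
Form the spaces $H$ for $V_L$. By Lemma~\ref{null}(b) their elements have reach $N$ with respect to $\widetilde V_L$ too. The same proof therefore gives $\F_k^{(n_0)}\subseteq T_k(\widetilde V_L)$ for large $k$, where $2n_0$ is the minimal norm of $L$. The classical bound $n_0\le\lfloor c/24\rfloor+1$ \cite[Ch.~7]{CS} shows that $\F_k^{(n_0)}$ contains all cusp forms in $\F_k$.
\end{proof}

\subsection{The coefficients below $n_0$}

If $V_1$ is not abelian, then $n_0=1$, and Theorem~\ref{B}(i) is already proved. In general it follows from \eqref{upper}, Proposition~\ref{high} and the next result.

\begin{proposition}\label{low}
For even $k\ge4n_0$, the map $T_k\to\F_k^{(1)}/\F_k^{(n_0)}$ is onto.
\end{proposition}

We work in the original VOA structure. The charge-zero subalgebra of $V$ is $W=S\otimes\Omega$. Here $S$ is the Heisenberg VOA of $\h$, a polynomial ring in the variables $h(-a)$ with $a\ge1$ and $h$ in a basis of $\h$. The algebra $\Omega=\C\one\oplus\Omega_{>0}$ is its commutant. We use \emph{degree} for polynomial degree in $S$, and write $w_d$ for the degree-$d$ part of $w\in W$.

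Let $L^S(n)$ be the Virasoro operators of $S$. For $n\ge2$ let $Q_n=L^S(-n)\one$, a quadratic polynomial, and let $\q\subset S$ be the ideal generated by the $Q_n$. On $W$, the operator $L(-n)$ with $n\ge2$ is multiplication by $Q_n$ plus an operator preserving degree. The operators $L(0)$ and $L(\pm1)$ preserve degree.

\begin{lemma}\label{symbol}
Let $w\in W\cap\sum_{n\ge1}L(-n)V$ have weight $k\ge2$ and degree at most $d$. Then $w_d\in\q W+L(-1)W$.
\end{lemma}

\begin{proof}
\emph{Step 1: $S$ is free over the polynomial ring $\C[Q_2,Q_3,\dots]$.} Choose a basis $x,y,z,v^1,v^2,\dots$ of $\h$ such that, writing $x_a=x(-a)$ and so on,
\[
Q_n=\sum_{a+b=n}\Big(x_ay_b+z_az_b+\sum_jv^j_av^j_b\Big).
\]
Give the variables $x_a,y_a,z_a,v_a^j$ the costs $(a+\frac12)^2$, $(a-\frac12)^2$, $a^2$, $a^2+1$, and extend additively to monomials. The unique cheapest monomial of $Q_{2a}$ is $z_a^2$, and that of $Q_{2a+1}$ is $x_ay_{a+1}$. These monomials involve pairwise disjoint sets of variables. So every monomial is uniquely a product of some of them and a monomial divisible by none of them. By triangularity in each weight space, the monomials of the latter kind form a basis of $S$ over $\C[Q_2,Q_3,\dots]$.

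\emph{Step 2.} Put $U=\sum_{n\ge2}L(-n)W$. Let $\mathcal B$ be a basis of $W$ over $\C[Q_2,Q_3,\dots]$, homogeneous in weight and degree. The vectors
\[
L(-m_1)\cdots L(-m_j)\,b\qquad(m_1\ge\dots\ge m_j\ge2,\ b\in\mathcal B)
\]
have top-degree parts $Q_{m_1}\cdots Q_{m_j}b$, which form a basis of $W$. So the vectors themselves form a basis, and by the Poincar\'e--Birkhoff--Witt theorem those with $j\ge1$ span $U$. Therefore the top-degree parts of elements of $U$ are exactly the elements of $\q W$ that are homogeneous in degree.

\emph{Step 3.} The operators $L^S(0)$ and $L^S(\pm1)$ are derivations of $S$ preserving the span of the $Q_n$. So $W/\q W$ is an $\mathfrak{sl}_2$-module, and its weights are nonnegative. A nonzero vector of weight $h>0$ killed by $L(-1)$ would generate a finite-dimensional submodule containing the weight $-h$. Hence $L(-1)$ is injective on $W/\q W$ in positive weight.

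\emph{Step 4.} Projecting to charge zero, write $w=L(-1)w'+w''$ with $w'\in W$ of weight $k-1$ and $w''\in U$. Choose this decomposition with the degree $e$ of $w'$ as small as possible. Suppose $e>d$. Then $L(-1)w'_e=-w''_e\in\q W$ by Step 2, so $w'_e\in\q W$ by Step 3. By Step 2 we can lower the degree of $w'$ by subtracting an element of $U$. Since $L(-1)U\subseteq U$, this contradicts the choice of $w'$. Hence $w'$ and $w''$ have degree at most $d$, and $w_d=L(-1)w'_d+w''_d$ with $w''_d\in\q W$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{low}]
In orthonormal coordinates on $\h$, consider the isotropic loop
\[
\xi(\theta)=(\cos\theta,\sin\theta,\ii,0,\dots,0),\qquad \langle\xi(\theta+z),\xi(\theta)\rangle=\cos z-1 .
\]
Define an algebra homomorphism from $S$ to trigonometric polynomials by
\[
h(-a)\mapsto\langle h,\xi^{(a-1)}(\theta)\rangle/(a-1)!\,.
\]
It kills each $Q_n$, because $\langle\xi,\xi\rangle=0$, and it turns $L^S(-1)$ into $d/d\theta$. Tensor it with the projection $\Omega\to\C\one$ and average over $\theta$. The result is a functional $\varepsilon$ on $W$ that vanishes on $\q W+L(-1)W$.

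For $1\le n<n_0$ we have $V_n\subset W$. Let $K_n\in W$ be the weight-$k$ component of $\sum_iY(e_i,1)e^i$, where $\{e_i\}$ and $\{e^i\}$ are dual bases of $V_n$. Vectors of different degrees are orthogonal. Vectors in $V_n$ have degree at most $n$, and those homogeneous of degree $n$ make up $\operatorname{Sym}^n(\h(-1))\otimes\one$. So $K_n$ has degree at most $2n$, and its part of degree $2n$ consists of the contraction-free terms coming from this subspace. Hence
\[
\varepsilon\big((K_n)_{2n}\big)=\pm\frac1{n!}\times\big(\text{coefficient of }z^{k-2n}\text{ in }(\cos z-1)^n\big).
\]
This is nonzero, because $k-2n$ is even and at least $2n$, and $(\cosh z-1)^n$ has positive coefficients in all such degrees.

Apply Lemma~\ref{symbol} with $d=2n$ to a linear combination of $K_1,\dots,K_n$ in which $K_n$ has nonzero coefficient. It shows that no such combination lies in $\sum_{m\ge1}L(-m)V$. So $(K_1,\cdot),\dots,(K_{n_0-1},\cdot)$ are linearly independent functionals on $P_k$.

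Decomposing $V_n$ into descendants of primary vectors and using the Ward identities, we see that $(K_n,\cdot)$ is a linear combination of $\sigma_1,\dots,\sigma_n$ on $P_k$. Hence $\sigma_1,\dots,\sigma_{n_0-1}$ are linearly independent on $P_k$. By \eqref{blocks}, so are the functionals $v\mapsto a_n(Z(v))$ for $1\le n<n_0$. This proves the proposition and completes the proof of Theorem~\ref{B}.
\end{proof}

\end{document}
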